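# The cubic NLS with non-decaying data: global well-posedness at the sharp Sobolev threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing and defocusing cubic Schrödinger equations on the line have unique global solutions, depending continuously on the data, for all data in the uniformly local Sobolev space $H^s_{ul}$, $s>0$. No decay, smallness or arithmetic condition is imposed. The statement is false for $s=0$. We also prove that bounded distributional solutions are unique.

## 1. Introduction

Consider
$$iu_t+u_{xx}+2\sigma|u|^2u=0,\qquad u(\cdot,0)=u_0,\qquad x\in\mathbb R,\tag{1}$$
where $\sigma=1$ (focusing) or $\sigma=-1$ (defocusing). If $u_0$ neither decays nor is periodic, the usual conserved quantities are infinite. We determine how much Sobolev regularity guarantees a global solution for such data.

### Previous results

For decaying data, Harrop-Griffiths, Killip and Vişan [7] proved sharp global well-posedness in $H^s(\mathbb R)$, $s>-1/2$. For bounded or almost periodic data, local theories are due to Oh [11], Dodson–Soffer–Spencer [4] and Zhao [14]. Global defocusing solutions were found for certain limit periodic data [12] and for small analytic quasi-periodic data with Diophantine frequencies [6].

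The best general global results date from September 2026.

* Kotani, Wang, Xu and Zhang [10] construct global solutions for both signs when $u_0\in W^{5,\infty}$. They prove global well-posedness in the modulation space $M^5_{\infty,1}$.
* Klaus [9] proves global well-posedness in $M_{\infty,1}$ for the defocusing sign.

Thus the focusing theory for general non-decaying data required five bounded derivatives. For neither sign did these results cover general Hölder data, or $\operatorname{sgn}\sin x+\operatorname{sgn}\sin\sqrt2x$.

### New results

Fix an even $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $\|f\|_{H^b_{ul}}=\sup_y\|\chi(\cdot-y)f\|_{H^b}$.

At low regularity we read (1) through its Lax pair. Let $J=\operatorname{diag}(1,-1)$ and
$$Q=Q[u]=\begin{pmatrix}0&u\\-\sigma\bar u&0\end{pmatrix},\quad U=-izJ+Q,\quad X=iJQ,\quad Z=-2iz^2J+3zQ+2i\sigma|u|^2J.$$
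Consider the system
$$\Phi_x=U\Phi,\qquad \Phi_t=(X\Phi)_x+Z\Phi.\tag{2}$$
For smooth $u$, the second equation is the usual $\Phi_t=V\Phi$ with $V=2zU+iJQ_x+i\sigma|u|^2J$, and
$$U_t-V_x+[U,V]=Q[u_t-iu_{xx}-2i\sigma|u|^2u].\tag{3}$$
So (1) is the compatibility condition of (2). Unlike (1), system (2) is only quadratic in $u$.

**Definition.** Let $u_0\in L^2_{ul}$. A function $u$ is a *Lax solution* on $[0,T]$ with datum $u_0$ if
$$\sup_y\int_0^T\!\!\int_y^{y+1}|u|^2\,dx\,dt<\infty\tag{4}$$
and there is a locally bounded measurable $\Phi:\mathbb R\times[0,T]\times\mathbb C\to SL_2(\mathbb C)$, entire in $z$, such that:

* for each $z$, system (2) holds in distributions;
* the trace $\Phi_0$ at $t=0$ solves $\Phi_0'=U[u_0]\Phi_0$ with $\Phi_0(0)=I$.

The trace exists by the second equation of (2). Negative times are treated by the symmetry $u\mapsto\bar u(x,-t)$.

**Theorem A.** *Let $\sigma=\pm1$, $0<s<\frac12$ and $\frac12-s<a<\frac12$. Every $u_0\in H^s_{ul}$ has a unique global Lax solution $u$, with the following properties.*

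1. *$u\in C(\mathbb R;H^{-a}_{loc})\cap L^\infty_{loc}(\mathbb R;H^{-a}_{ul})$ and $u(0)=u_0$.*
2. *If $u_{0,n}$ is bounded in $H^s_{ul}$ and tends to $u_0$ in $L^2_{loc}$, then $u_n\to u$ in $L^2_{loc}(\mathbb R^2)$ and in $C([-T,T];H^{-a}_{loc})$ for every $T$. In particular, $u$ is the limit of every such sequence of Schwartz solutions.*
3. *If $\|u_0\|_{H^s_{ul}}\le A$, then*
$$\sup_{T\ge1}\sup_y\frac1{T^2}\int_{-T}^T\int_{|x-y|\le T}|u|^2\,dx\,dt\le C(s,A).$$
4. *If $s>\frac13$, then $u\in L^3_{loc}(\mathbb R^2)$ and (1) holds in distributions.*

Data with $s\ge\frac12$ are included by embedding. The theorem covers bounded Hölder data of every positive exponent. Part 4 covers bounded data of uniformly locally bounded variation, such as the example above.

**Theorem B.** *A datum in $L^2_{ul}$ has at most one Lax solution on $[0,T]$. Every distributional solution of (1) in $L^\infty([0,T];L^2_{ul})\cap L^3_{loc}(\mathbb R\times[0,T])$ is a Lax solution. In particular, bounded distributional solutions are unique.*

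Hence our solutions agree with those of [9, 10] when both are defined. For KdV, uniqueness of bounded solutions is due to Chapouto, Killip and Vişan [3].

**Theorem C.** *For either sign, the smooth bounded datum $e^{-ix^2/4}$ has no Lax solution on $[0,1]$. Its unique solution on $[0,1)$ has no distributional limit as $t\uparrow1$.*

**Corollary D.** *If $u_0\in H^s_{ul}$ is almost periodic, meaning that its translates are precompact in $L^2_{ul}$, then $u(t)$ is almost periodic in $H^{-a}_{ul}$ for all $t$.*

This applies to $u_0(x)=f(\alpha x)$ for every Hölder function $f$ on $\mathbb T^d$ and every $\alpha\in\mathbb R^d$.

The loss of half a derivative in Theorem A already occurs for the linear flow, as the data $N^{-s}\chi(x/N)e^{-ix^2/4}$ show. We do not address persistence of $M_{\infty,1}$ regularity for the focusing equation.

### Method

The first equation of (2) is a driven two-level system in the "time" $x$. Barata [1] solves such systems by passing to a Riccati equation, choosing the integration constant at each order so that no secular term arises, and dominating the resulting quadratic recursion by Catalan numbers. The bounds are then uniform on the whole line although the driving does not decay. We use this scheme at complex level splitting, to pass in both directions between Sobolev norms and a positive conserved density $\rho_z$.

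The density $\rho_{\xi+i\eta}$ travels at velocity $-4\xi$, up to an error. We control it on windows whose length is proportional to that speed. In the focusing case, a subharmonicity argument handles the poles of the Riccati solution.

The use of microscopic conservation laws for local smoothing follows [7], and the defocusing density appears in [9]. The uniqueness proof adapts the Phragmén–Lindelöf argument of Bennewitz [2].

### Notation

Write $z=\xi+i\eta$ and $\theta=zx+2z^2t$. Constants in $\lesssim$ may depend on $s,a,A$. Those in $\lesssim_T$ may also depend on $T\ge1$.

For $L\ge1$, $\phi_L$ denotes any translate of $\operatorname{sech}(x/L)$. Thus $|\phi_L'|\le\phi_L/L$ and $|\phi_L^{(j)}|\lesssim_j L^{-j}\phi_L$. For a positive measure $\mu$ and $L\le L'$, a covering argument gives
$$\sup\frac1{L'}\int\phi_{L'}\,d\mu\lesssim\sup\frac1L\int\phi_L\,d\mu,\tag{5}$$
where the suprema are over translates. For concentric weights put
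$$w_{L,L'}(x)=\int_{-\infty}^x\Big(\frac{\phi_L}L-\frac{\phi_{L'}}{L'}\Big).$$
The two terms have equal total integrals, so $|w_{L,L'}|\lesssim\phi_{L'}$.

## 2. The Riccati equation

### 2.1 Identities

Let $u$ be a Lax solution and $\psi=\Phi c$, where $c\in\mathbb C^2\setminus\{0\}$. Then $|\psi|$ is locally bounded above and below, $\psi_x\in L^2_{loc}$, and $\psi_t\in\partial_xL^2_{loc}+L^1_{loc}$. Mollification in $x$ therefore justifies the chain rule
$$\partial_tf(\psi)=\partial_x\big(Df(\psi)X\psi\big)-D^2f(\psi)(U\psi,X\psi)+Df(\psi)Z\psi\tag{6}$$
for smooth $f$, including the initial value at $t=0$. With $f=\log|\psi|$ we get, for a.e. $t$,
$$\Big|\int\chi(x-y)\log\frac{|\psi(x,t)|}{|\psi(x,0)|}\,dx\Big|\lesssim\int_0^T\!\!\int_{y+\operatorname{supp}\chi}(1+|z|^2+|u|^2).\tag{7}$$

For $\mathcal N=|\psi_1|^2+\sigma|\psi_2|^2$ we get
$$\mathcal N_x=2\eta(|\psi_1|^2-\sigma|\psi_2|^2),\qquad \mathcal N_t=4\xi\mathcal N_x-8\eta\operatorname{Im}(u\psi_2\bar\psi_1).\tag{8}$$
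The quotient $m=\psi_2/\psi_1$ solves
$$m_x=2izm-\sigma\bar u-um^2.\tag{9}$$

Suppose $\eta>0$ and $\mathcal N>0$. Define
$$\rho=\frac{4\eta|m|^2}{1+\sigma|m|^2}\ge0,\qquad F=-\sigma\log\big(\mathcal N|e^{i\theta}|^2\big).$$
Then (8) gives
$$F_x=\rho,\qquad F_t=4\xi\rho+r,\qquad |r|\le2|u|\sqrt{\rho(4\eta-\sigma\rho)}.\tag{10}$$
In particular, $\rho_t=(4\xi\rho+r)_x$. If $\sigma=1$, these formulas remain valid at poles of $m$, and $\rho\le4\eta$.

Finally, put $\ell=\sigma\log(1+\sigma|m|^2)\ge0$ and $h=-2\sigma um$. By (9),
$$\operatorname{Re}h=\rho+\ell_x.\tag{11}$$

We use the following classical facts [5]. Schwartz data have global Schwartz solutions. For these, (2) has nonvanishing Jost solutions $\psi^\pm$, holomorphic in $\eta>0$ and decaying as $x\to\pm\infty$ respectively. Put $m^-=\psi^-_2/\psi^-_1$ and $m^+=\psi^+_1/\psi^+_2$. As $z\to\infty$ in the upper half-plane,
$$e^{i\theta}\psi^-=\binom10+O(|z|^{-1}),\quad e^{-i\theta}\psi^+=\binom01+O(|z|^{-1}),\quad m^-=\frac{\sigma\bar u}{2iz}+O(|z|^{-2}),\tag{12}$$
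uniformly in $x$ and for bounded $t$. We use (12) only qualitatively.

Let $\rho^\pm$ be the densities built from $m^\pm$. The symmetry $u\mapsto\sigma\bar u(-x,-t)$ exchanges them, so both obey the conservation law above. An omitted superscript means $-$. If $\sigma=-1$, then (8) implies $|m^\pm|<1$.

### 2.2 The secular-free series

Let
$$\mathcal R_zg(x)=\int_{-\infty}^xe^{2iz(x-y)}g(y)\,dy.$$
This inverts $\partial_x-2iz$ with the only integration constant that keeps the result bounded.

**Lemma 1.** *Let $\mathcal Y$ be a Banach space embedded in $L^\infty$. Suppose*
$$\|\mathcal R_z\bar f\|_{\mathcal Y}\le\alpha,\qquad \|\mathcal R_z(fg_1g_2)\|_{\mathcal Y}\le\beta\|g_1\|_{\mathcal Y}\|g_2\|_{\mathcal Y},\qquad\alpha\beta\le\tfrac18.$$
*Then (9), with $u=f$, has a solution with $\|m\|_{\mathcal Y}\le2\alpha$. For Schwartz $f$, this solution is $m^-$.*

*Proof.* Put $c_1=-\sigma\mathcal R_z\bar f$ and $c_n=-\sum_{p=1}^{n-1}\mathcal R_z(fc_pc_{n-p})$. By induction,
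$$\|c_n\|_{\mathcal Y}\le\mathrm{Cat}_{n-1}\alpha^n\beta^{n-1}\le\alpha(4\alpha\beta)^{n-1},$$
where $\mathrm{Cat}_j$ are the Catalan numbers. So $m=\sum c_n$ converges and solves (9). The vector
$$\exp\Big(-izx+\int_0^xfm\Big)\binom1m\tag{13}$$
solves $\psi_x=U\psi$. For Schwartz $f$ it decays at $-\infty$, so it is a multiple of $\psi^-$. ∎

**Lemma 2.** *Let $\|f\|_{L^2_{ul}}\le A$ and $\kappa=C_1(1+A^2)$, where $C_1$ is a sufficiently large absolute constant. For $\eta\ge\kappa$, equation (9) with $u=f$ has a solution satisfying*
$$|m|\le\tfrac14,\qquad\int\phi_L\rho_z\,dx\le C_0LA^2/\eta,\tag{14}$$
*with $C_0$ absolute. If also $\|f\|_{H^s_{ul}}\le A$, then for $\lambda\ge\kappa$,*
$$\iint\langle\xi\rangle^{2s}\phi_L\,\rho_{\xi+i\lambda}\,dx\,d\xi\lesssim_\lambda L.\tag{15}$$
*The same statements hold for $m^+$ and $\rho^+$.*

*Proof.* We have $\mathcal R_{i\eta}|f|\le CA\eta^{-1/2}\le\frac18$. Lemma 1 with $\mathcal Y=L^\infty$ gives $|m|\le\frac14$.

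Next, $|m|\le|\mathcal R_z\bar f|+\mathcal R_{i\eta}|fm|$. By Cauchy–Schwarz, $(\mathcal R_{i\eta}|fm|)^2\le CA^2\mathcal R_{i\eta}|m|^2$. Also $\int\phi_L\mathcal R_{i\eta}g\le\eta^{-1}\int\phi_Lg$ for $g\ge0$. Since $A^2/\eta$ is small, we obtain
$$\int\phi_L|m|^2\le C\int\phi_L|\mathcal R_z\bar f|^2\le C\eta^{-2}\int\phi_L|f|^2.$$
This proves (14).

For fixed $x$, $|\mathcal R_{\xi+i\lambda}\bar f(x)|$ is the modulus of the Fourier transform, at $2\xi$, of
$$y\mapsto 1_{y<x}\,e^{-2\lambda(x-y)}\bar f(y).$$
This function is bounded in $H^s$ uniformly in $x$, because indicators of half-lines are multipliers on $H^s$ for $s<\frac12$. Together with the first inequality for $\int\phi_L|m|^2$, this proves (15). Reflection gives the statements for $m^+$. ∎

The next lemma goes in the opposite direction.

**Lemma 3.** *Let $f$ be Schwartz. Suppose that $\sup_y\int_y^{y+1}\rho_{i\eta}\,dx\le C_*\eta^{-2s}$ for all $\eta\ge\eta_0\ge1$. There are $C,\eta_1$, depending only on $s,a,C_*,\eta_0$, such that for $\eta\ge\eta_1$,*
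$$\|f\|_{H^{-a}_{ul}}\le C,\qquad\|m^\pm_{i\eta}\|_{H^{1-a}_{ul}}\le C,\qquad |m^\pm_{i\eta}|\le C\eta^{-s}\le\tfrac12.\tag{16}$$

*Proof.* Define
$$\|g\|_{b,\eta}=\sup_y\big\|(\eta^2-\partial_x^2)^{b/2}(\chi(\cdot-y)g)\big\|_2,$$
and put
$$\gamma(\eta)=\eta^{a-1/2}\|f\|_{-a,\eta},\qquad\|g\|_{\mathcal Y_\eta}=\eta^{a-1/2}\|g\|_{1-a,\eta}.$$
Since $1-a>\frac12$, the space $H^{1-a}$ embeds in $L^\infty$ and its elements are multipliers on $H^{-a}$. Scaling and localization give, uniformly in $\eta\ge1$,
$$\|g\|_\infty\lesssim\|g\|_{\mathcal Y_\eta},\qquad\|vg\|_{-a,\eta}\lesssim\|v\|_{-a,\eta}\|g\|_{\mathcal Y_\eta}.$$
We also have $\|\mathcal R_{i\eta}v\|_{1-a,\eta}\lesssim\|v\|_{-a,\eta}$. Indeed, $(\partial_x+2\eta)(\chi\mathcal R_{i\eta}v)=\chi v+\chi'\mathcal R_{i\eta}v$, and Minkowski's inequality controls the last term.

Hence Lemma 1 applies whenever $\gamma(\eta)\le c$, for a small constant $c$. Using reflection for $m^+$, it gives
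$$\|m^\pm_{i\eta}\|_{\mathcal Y_\eta}\lesssim\gamma(\eta),\qquad|m^\pm_{i\eta}|\le\tfrac12.\tag{17}$$

Assume $\eta\ge\eta_0$ and $\gamma(\eta)\le c$. For $M\ge\eta$ we have $\gamma(M)\le(M/\eta)^{a-1/2}\gamma(\eta)$, so (17) holds at $M$. Equation (9) and the hypothesis yield
$$\|f\|_{-1,M}\lesssim\|m_{iM}\|_{L^2_{ul}}+M^{a-1}\|fm_{iM}^2\|_{-a,M}\lesssim M^{-1/2}\big(C_*^{1/2}M^{-s}+\gamma(M)^3\big).$$
With $M$ running over $\eta,2\eta,4\eta,\dots$, we have $(\eta^2+k^2)^{-a}\lesssim\sum_MM^{2-2a}(M^2+k^2)^{-1}$. Since $0<1-2a<2s$, it follows that
$$\gamma(\eta)^2\lesssim\sum_M(M/\eta)^{1-2a}\big(C_*M^{-2s}+\gamma(M)^6\big)\lesssim C_*\eta^{-2s}+\gamma(\eta)^6.$$
For small $c$ the last term is absorbed. The function $\gamma$ is continuous and tends to $0$ at infinity. A continuity argument therefore gives $\gamma(\eta)\lesssim C_*^{1/2}\eta^{-s}$ for all $\eta\ge\eta_1$. With (17), this proves (16). ∎

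### 2.3 Localized spectral measures

Let $u$ be a Schwartz solution and $\lambda\ge1$. Assume that either $\sigma=-1$, or $|m|\le\frac12$ throughout $\eta\ge\lambda$. In that half-plane $h$ is holomorphic, $0\le\ell\le\rho/(2\eta)$, and $h=i|u|^2/z+O(|z|^{-2})$.

For a real, smooth, exponentially decaying weight $w$, define
$$d\nu_w(\xi)=\frac1\pi\Big(\int w\operatorname{Re}h_{\xi+i\lambda}\,dx\Big)d\xi=\frac1\pi\Big(\int(w\rho-w'\ell)_{\xi+i\lambda}\,dx\Big)d\xi.$$
For $\phi=\phi_L$, the measure $\nu_\phi$ is positive and comparable to $(\int\phi\rho_{\xi+i\lambda}\,dx)\,d\xi$. The Schwarz integral formula and its limit as $K\to\infty$ give
$$\int wh_{i(\lambda+K)}\,dx=\int\frac{d\nu_w}{K+i\xi},\qquad\int w|u|^2dx=\nu_w(\mathbb R).\tag{18}$$

Let $z=i\eta$ with $\eta=\lambda+K$. Taking real parts in (18),
$$\int\phi\rho_{i\eta}\le2\int\frac{K\,d\nu_\phi}{K^2+\xi^2}\le\frac2K\int\phi|u|^2.\tag{19}$$
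Put
$$W_\eta=u+2\sigma\eta\,\overline{m_{i\eta}},\qquad E_K(\xi)=\frac{\xi^2}{K^2+\xi^2}.$$
Expanding the square and using (11),
$$|W_\eta|^2-\sigma\eta\rho|m|^2=|u|^2-\eta\operatorname{Re}h-\eta\ell_x.$$
So (18) and (19) imply
$$\int\phi\big(|W_\eta|^2-\sigma\eta\rho|m|^2\big)\le\int E_K\,d\nu_\phi+\frac1K\int\phi|u|^2.\tag{20}$$

## 3. The a priori estimate

**Proposition 4.** *Let $u$ be a Schwartz solution with $\|u_0\|_{H^s_{ul}}\le A$, and let $T\ge1$. Then*
$$\sup_y\int_0^T\!\!\int_{|x-y|\le T}|u|^2\lesssim T^2.\tag{21}$$
*There are $C,\eta_1$, depending only on $s,a,A,T$, such that for $\eta\ge\eta_1$ the bounds (16) hold for $f=u(t)$, $0\le t\le T$, and*
$$\sup_y\int_0^T\!\!\int_y^{y+1}|W_\eta|^2\le C\eta^{-2s}.\tag{22}$$

### 3.1 The focusing case

Let $N_0\ge1$ be a large number, to be chosen depending only on $s,A$, and put $L=N_0T$. In this subsection weights move: they are functions of $x+4\xi_0t-y$. For $0\le\tau\le T$ put
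$$S=S(\tau)=\sup_{y,\xi_0}\frac1{LT}\int_0^\tau\!\!\int\phi_L|u|^2\,dx\,dt.$$
This is finite and continuous in $\tau$, and $S(0)=0$. Write $\varrho=\rho^-+\rho^+$.

**Step 1: transport.** Work on a line $\eta=\lambda\ge\kappa$. Constants in this step may depend on $\lambda$. By (10), for every $N>0$,
$$\varrho_t=(4\xi\varrho+r)_x,\qquad|r|\le N\varrho+C|u|^2/N.$$
For a moving weight $w$,
$$\frac d{dt}\int w\varrho=-\int w'\big(4(\xi-\xi_0)\varrho+r\big).\tag{23}$$
Let $N\ge N_0$, $|\xi-\xi_0|\le N$ and $G(t)=\int\phi_{NT}\varrho$. Then
$$|G'|\le\frac5TG+\frac C{N^2T}\int\phi_{NT}|u|^2.$$
By (5) and Gronwall's inequality,
$$G(t)\le e^5G(0)+CTS/N\qquad(0\le t\le\tau).\tag{24}$$

Let $N$ run over $N_0,2N_0,4N_0,\dots$. Define
$$I_{N_0}=\{|\xi-\xi_0|\le N_0\},\qquad I_N=\{N/2<|\xi-\xi_0|\le N\}\quad(N>N_0),$$
and put $b_N=\sup_{I_N}\langle\xi\rangle^{-2s}$.

We have $\sum b_N\lesssim1$, uniformly in $\xi_0$ and $N_0$. Indeed, the terms with $N\le|\xi_0|/2$ contribute $O(\langle\xi_0\rangle^{-2s}\log(2+|\xi_0|))$. Those with $N>\max(N_0,4|\xi_0|)$ are $O(N^{-2s})$. Only boundedly many terms remain.

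For $N>N_0$ and $\xi\in I_N$, use $w=w_{L,NT}$ in (23). After multiplication by $\operatorname{sgn}(\xi-\xi_0)$, the bracket in (23) lies between $N\varrho-C|u|^2/N$ and $5N\varrho+C|u|^2/N$. Integrating in time and using (24),
$$\frac NL\int_0^\tau\!\!\int\phi_L\varrho\lesssim G(0)+TS/N.$$
For $N=N_0$ this inequality follows directly from (24). Now integrate it and (24) over $I_N$, and apply (15):
$$\sup_{t\le\tau}\int_{I_N}\!\int\phi_L\varrho\,dx\,d\xi+\frac NL\int_0^\tau\!\!\int_{I_N}\!\int\phi_L\varrho\,dx\,d\xi\,dt\lesssim T(Nb_N+S).\tag{25}$$

**Step 2: the angle between the Jost solutions.** Take $\lambda=\kappa$, and assume $S\le N_0$.

The Wronskian $\Delta(z)=\det(\psi^-,\psi^+)$ is independent of $(x,t)$ and tends to $1$ at infinity. It has no zeros in $\eta\ge\kappa$, since $|m^\pm|\le\frac14$ there at $t=0$. Define
$$\omega=\log\frac{|\psi^-|^2|\psi^+|^2}{|\Delta|^2}=\log\frac{(1+|m^-|^2)(1+|m^+|^2)}{|1-m^-m^+|^2}\ge0.$$
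By (8), $\omega_x=\rho^+-\rho^-$.

Fix $z=\xi+i\kappa$ and $t\le\tau$. Apply (24) with $\xi_0=\xi$ and $N=N_0$, and use (14). The mean of $\varrho$ over any interval $[x,x+L]$ is at most
$$C'A^2/\kappa+CS/N_0^2,$$
with $C'$ absolute. This is at most $\kappa/2$ if $C_1$, and then $N_0$, are large.

Choose a point of the interval where $\varrho$ does not exceed its mean. There $|m^\pm|\le\frac12$, so $\omega\lesssim|m^-|^2+|m^+|^2\lesssim\varrho$. Integrating $|\omega_x|\le\varrho$ from that point gives
$$\omega(x,t,\xi+i\kappa)\lesssim\int_x^{x+L}\varrho_{\xi+i\kappa}(x',t)\,dx'.\tag{26}$$

**Step 3: recovering the mass.** Fix $\zeta=\xi_1+i(\kappa+K)$ with $K>0$, and let
$$Pg=\frac1\pi\int\frac{K\,g(\xi+i\kappa)}{K^2+(\xi-\xi_1)^2}\,d\xi.$$
The functions $f^\pm=\log|e^{\mp i\theta}\psi^\pm|^2$ are bounded, continuous and subharmonic in $\eta\ge\kappa$. Hence
$$d^\pm:=Pf^\pm-f^\pm(\zeta)\ge0.$$
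Since $\log|\Delta|$ is bounded and harmonic there,
$$d^-+d^+=P\omega-\omega(\zeta)\le P\omega.$$
Also $f^-_x=-\rho^-$, so $d^-_x=\rho^-_\zeta-P\rho^-$. Integrate this against $\phi_L$, and use $0\le d^-\le P\omega$ and (26):
$$\int\phi_L\rho^-_\zeta\le\int\phi_LP\rho^-+\frac1L\int\phi_LP\omega\lesssim\int\phi_LP\varrho.\tag{27}$$
Multiply by $K$ and let $K\to\infty$. By (12), $K\rho_\zeta^-\to|u|^2$. Fatou's lemma gives
$$\int\phi_L|u|^2\,dx\lesssim\iint\phi_L\varrho_{\xi+i\kappa}\,dx\,d\xi.$$
Together with (25), this yields
$$S\lesssim\sum_N(b_N+S/N)\lesssim1+S/N_0.$$
The constants do not depend on $N_0$ or $T$. For large $N_0$, the assumption $S\le N_0$ therefore improves to $S\le C<N_0$. By continuity, $S(T)\lesssim1$. This proves (21).

**Step 4: high frequencies.** For $t\le T$ and any interval $I$ of length $K\ge N_0$, we claim that
$$\int_I\int\phi_L\varrho_{\xi+i\kappa}\,dx\,d\xi\lesssim_TK^{1-2s}.$$
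If the center of $I$ lies in $[-2K,2K]$, sum (25) with $\xi_0=0$ over $N\le6K$. Otherwise take $\xi_0$ to be the center and sum over $N\le K$, where $b_N\le K^{-2s}$. Both cases give the claim.

By (27), it follows that $\int\phi_L\rho^-_{\xi_1+i\eta}\lesssim_T\eta^{-2s}$ for $\eta\ge\kappa+N_0$, uniformly in $\xi_1$.

The Riccati solution for the potential $e^{2i\xi_1x}u$ at $i\eta$ is $e^{-2i\xi_1x}m_{\xi_1+i\eta}$. Apply Lemma 3 to all these potentials. This proves (16), and shows that $|m|\le\frac12$ in a whole half-plane $\eta\ge\lambda$, with $\lambda=\lambda(s,a,A,T)\ge\kappa$.

Section 2.3 now applies with this $\lambda$. Use (25) on the line $\eta=\lambda$, with $\xi_0=0$:
$$\int_0^T\!\!\int E_K\,d\nu_{\phi_L}\,dt\lesssim_T\sum_N\min(1,N^2/K^2)\,N^{-2s}\lesssim K^{-2s}.$$
For $\eta=\lambda+K\ge2\lambda$, estimates (16), (19) and (21) give $\iint\phi_L\eta\rho|m|^2\lesssim_T\eta^{-2s}$. Hence (20) proves (22), after enlarging $\eta_1$. ∎

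### 3.2 The defocusing case

Here all weights are stationary, and we use Section 2.3 with $\lambda=\kappa$.

From $\psi_t=V\psi$ and (9),
$$\partial_x\log(e^{i\theta}\psi_1)=um,\qquad\partial_t\log(e^{i\theta}\psi_1)=4z\,um-2i|u|^2+i(um)_x+i(um)^2.$$
Since $h=2um$,
$$h_t=\partial_x\big(4zh-4i|u|^2+ih_x+2i(um)^2\big).$$
Take $z=i\eta$ with $\eta=\kappa+K$ and $K\ge1$. By (18),
$$\frac d{dt}\int\frac{d\nu_w}{K+i\xi}=-4\int\frac{\xi\,d\nu_{w'}}{K+i\xi}-2i\int w'(um)^2+O\Big(\frac{\|\nu_{w'}\|+\|\nu_{w''}\|}K\Big),\tag{28}$$
where $\|\cdot\|$ denotes total variation.

We have $um=W_\eta m+2\eta|m|^2$. Cauchy–Schwarz, with the unit vector $(|m|,\sqrt{1-|m|^2})$, gives $|um|^2\le|W_\eta|^2+\eta\rho|m|^2$. So (20) yields
$$\int\phi|um|^2\le\int E_K\,d\nu_\phi+\frac1K\int\phi|u|^2.\tag{29}$$

Let $D\ge1$ be a large parameter. For $K\in\{1,2,4,\dots\}$ put $L_K=DKT$ and
$$B_K(\xi)=\frac{4K}{4K^2+\xi^2}-\frac K{K^2+\xi^2}=\frac{3K\xi^2}{(K^2+\xi^2)(4K^2+\xi^2)}.$$
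With suprema over translates, and over $t\in[0,T]$ where relevant, define
$$\mathcal E(K,L)=\sup\frac1L\int_0^T\!\!\int E_K\,d\nu_{\phi_L}\,dt,\qquad\mathcal M=\sup\frac1{L_1}\int_0^T\!\!\int\phi_{L_1}|u|^2,$$
$$g_K=\sup\int B_K\,d\nu_{\phi_{L_K}},\qquad g_*=\sup\int\frac{d\nu_{\phi_{L_1}}}{1+\xi^2}.$$
Put
$$Y=\mathcal M+\sup_KK^{2s}\mathcal E(K,L_K),\qquad Y'=Y+DT.$$
By (12), $Y$ is finite. Until $D$ is fixed, all constants are independent of $D$.

**Step 1: fixed times.** Take $w=\phi_{L_K}$ in (28), and combine the real parts at $K$ and $2K$ to form $B_K$. Use $|\xi|B_K\lesssim E_K$, (29) and (5). The change of $\int B_K\,d\nu_w$ over $[0,T]$ is then
$$O\big(\mathcal E(K,L_K)+\mathcal M/K\big).$$
Its initial value is $O(DTK^{-2s})$, by (15) and $B_K\lesssim K^{-1-2s}|\xi|^{2s}$. The real part of (28) at $K=1$ controls $g_*$ in the same way. Thus
$$g_K\lesssim K^{-2s}Y',\qquad g_*\lesssim Y'.\tag{30}$$

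Decompose dyadically in $\xi$, using (5) for frequencies below $K$. Since $0<2s<1$,
$$\sup\int\frac{|\xi|\,d\nu_{\phi_{L_K}}}{K^2+\xi^2}\lesssim\frac{g_*}K+\sum_{M<K}\frac MKg_M+\sum_{M\ge K}g_M\lesssim K^{-2s}Y'.\tag{31}$$

**Step 2: local smoothing.** Let $L_1\le L\le L_K$ and $w=w_{L,L_K}$. Apart from its error term, the imaginary part of the right side of (28) is
$$4\int E_K\,d\nu_{w'}-2\operatorname{Re}\int w'(um)^2.$$
By (29), this is at least
$$\frac2L\int E_K\,d\nu_{\phi_L}-\frac6{L_K}\int E_K\,d\nu_{\phi_{L_K}}-\frac2K\int\Big(\frac{\phi_L}L+\frac{\phi_{L_K}}{L_K}\Big)|u|^2.$$
Integrate in time. The last term and the error in (28) contribute $O(\mathcal M/K)$. The boundary terms are controlled by (31), since $|\nu_w|\lesssim\nu_{\phi_{L_K}}$. Therefore
$$\mathcal E(K,L)\lesssim K^{-2s}Y'\qquad(L_1\le L\le L_K).\tag{32}$$

**Step 3: closing the estimate.** For dyadic $R\ge1$,
$$E_K\lesssim R^2KB_K+E_{RK},\qquad1\lesssim\frac{R^2}{1+\xi^2}+E_R.$$
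Hence
$$\mathcal E(K,L_K)\lesssim\frac{R^2}Dg_K+\mathcal E(RK,L_K),\qquad\mathcal M\lesssim\frac{R^2}Dg_*+\mathcal E(R,L_1).$$
By (30) and (32),
$$Y\lesssim(R^2/D+R^{-2s})(Y+DT).$$
Choose $R$ large and then $D$ large. We obtain $Y\lesssim T$, which proves (21).

For every real $K\ge1$, (19) and (30) give
$$\int\phi_1\rho_{i(\kappa+K)}\lesssim\frac{g_*}K+\sum_M\min\Big(\frac MK,\frac KM\Big)g_M\lesssim TK^{-2s}.$$
Lemma 3 now gives (16). Finally, (22) follows from (20) and from (32) with $L=L_1$, because $E_K$ decreases in $K$. ∎

## 4. Uniqueness of Lax solutions

Let $u,\tilde u$ be Lax solutions with the same datum $u_0$, where $\|u_0\|_{L^2_{ul}}\le A$. Let $\Phi,\tilde\Phi$ be their matrices, and put $H=\Phi\tilde\Phi^{-1}$. We show that $H=I$.

Constants in this section may depend on the solutions and on $(x,t)$, but not on $z$. Each estimate is proved for a.e. $(x,t)$ and a countable dense set of $z$, and then extends by continuity in $z$.

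**Step 1: finite order.** Apply (7) to the columns of $\Phi$ and $\tilde\Phi$, and use $|\partial_x\log|\psi||\le|z|+|u|$. This gives
$$|H(x,t,z)|\le e^{C(1+|z|^2)}.\tag{33}$$

**Step 2: bounds in a sector.** Let $\Sigma=\{\eta\ge\max(\kappa,|z|/2)\}$. For $z\in\Sigma$, let $m_0^\pm$ be the functions that Lemma 2 associates with $u_0$, and set
$$\psi^-=\Phi\binom1{m_0^-(0)},\qquad\psi^+=\Phi\binom{m_0^+(0)}1.$$
We claim that
$$|\psi^-|\le C|e^{-i\theta}|,\qquad|\psi^+|\le C|e^{i\theta}|\qquad(z\in\Sigma).\tag{34}$$
We treat $\psi=\psi^-$; the other case is its mirror image.

At $t=0$, $\psi$ is given by (13). Since $|m_0^-|\le\frac14$, (8) shows that it decays exponentially at $-\infty$. By (10) and (14),
$$|F(y,0)|\le C(1+|y|/|z|).\tag{35}$$

If $\sigma=-1$, we must check that $\mathcal N$ stays positive. By (4) and (7), $\liminf_{x\to-\infty}|\psi(x,t)|=0$. So (8) gives
$$\mathcal N(x,t)=2\eta\int_{-\infty}^x|\psi|^2.\tag{36}$$
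Thus $\mathcal N$ is locally bounded below by a positive constant, $|m|<1$, and (10) applies.

Still for $\sigma=-1$, multiply (11) by $\chi^2\rho$ and integrate. Since $\rho\ell_x=(\rho-4\eta\ell)_x$ and $0\le\rho-4\eta\ell\le\rho$,
$$\int\chi^2\rho^2\le2\int\chi|\chi'|\rho+2\int\chi^2|u|\rho.$$
Hence $\int\chi^2\rho^2\lesssim\int(\chi'^2+\chi^2|u|^2)$, and likewise for translates of $\chi$.

Put $q=|u|^2$ if $\sigma=1$, and $q=|u|^2+\rho^2$ if $\sigma=-1$. In both cases (10) gives
$$|F_t|\le8|z|F_x+q,\qquad\sup_y\int_0^T\!\!\int_y^{y+1}q\le C.$$
Integrate $F_t+8|z|F_x\ge-q$ over a parallelogram of velocity $8|z|$. Since $F$ is nondecreasing in $x$,
$$F(x,t)\ge\frac1{|z|}\int_{x-|z|}^xF(y,t)\,dy\ge\frac1{|z|}\int_{x-|z|}^xF(y-8|z|t,0)\,dy-\frac1{|z|}\int_0^T\!\!\int_{|y-x|\le(1+8T)|z|}q.$$
By (35), the right side is at least $-C$. In the same way, $F_t-8|z|F_x\le q$ and the interval $[x,x+|z|]$ give $F(x,t)\le C$.

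Therefore $\mathcal N\le C|e^{-i\theta}|^2$. For $\sigma=1$ this is (34). For $\sigma=-1$, use (36) and the fact that $|\psi|$ varies by a bounded factor on $[x-|z|^{-1},x]$.

**Step 3: $H$ is independent of $z$.** Let $\Psi=(\psi^-,\psi^+)$, and define $\tilde\Psi$ in the same way from $\tilde\Phi$. Then $H=\Psi\tilde\Psi^{-1}$ and $|\det\tilde\Psi|\ge\frac{15}{16}$. Each entry of $\Psi\operatorname{adj}\tilde\Psi$ is a difference of products $\psi_i^\mp\tilde\psi_j^\pm$. By (34), $H$ is bounded on $\Sigma$.

Let $\Gamma=\begin{pmatrix}0&-\sigma\\1&0\end{pmatrix}$. The matrix $\Gamma\,\overline{\Phi(\bar z)}\,\Gamma^{-1}$ also satisfies the Definition for $u$, and likewise for $\tilde u$. So $H$ is also bounded on the complex conjugate of $\Sigma$.

Apart from a bounded set, what remains are two sectors of opening $\pi/3$. By (33) and the Phragmén–Lindelöf principle, $H$ is bounded there too. By Liouville's theorem it is independent of $z$.

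**Step 4: $H=I$.** We have
$$H_x=UH-H\tilde U=-iz[J,H]+QH-H\tilde Q.$$
The coefficient of $z$ shows that $H$ is diagonal. The diagonal and off-diagonal parts then give $H_x=0$ and $QH=H\tilde Q$. Taking determinants, $|u|=|\tilde u|$. Thus $H$ also intertwines $U,X,Z$ with $\tilde U,\tilde X,\tilde Z$.

The product rule, justified as in (6), gives
$$H_t=(XH-H\tilde X)_x+XH\tilde U+UH\tilde X+ZH-H\tilde Z=(XU+UX)H.$$
Since $JQ=-QJ$, we have $XU+UX=0$. As $H=I$ at $t=0$, we conclude that $H=I$ and $u=\tilde u$. ∎

## 5. Completion of the proofs

We use the Aubin–Lions–Simon lemma [13] in this form: a sequence bounded in $L^2_tH^1_{loc}$, with time derivatives bounded in $L^1_tH^{-1}_{loc}$, is precompact in $L^2_tL^2_{loc}$.

**Lemma 5.** *Let $u_n\to u$ in $L^2_{loc}(\mathbb R\times[0,T])$, where $u$ satisfies (4). Let $u_{0,n}\to u_0\in L^2_{ul}$ in $L^2_{loc}$. Suppose that:*

* *$\Phi_n$ is as in the Definition for $u_n$ and $u_{0,n}$, except that $Z[u_n]$ is replaced by $Z[u_n]+\Theta_n$;*
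* *$\Theta_n\to0$ in $L^1_{loc}$, locally uniformly in $z$;*
* *the transfer matrices $\Phi_n(x,t,z)\Phi_n(y,t,z)^{-1}$ are locally bounded, uniformly in $n$.*

*Then $u$ is a Lax solution with datum $u_0$.*

*Proof.* Estimate (7) holds with $|\Theta_n|$ added to the integrand on the right. For a.e. $t$, it bounds each column of $\Phi_n$ at some point of $\operatorname{supp}\chi$. The transfer matrices then bound $\Phi_n$ locally, uniformly in $n$.

By (2) and the compactness lemma, a subsequence converges a.e. for each $z$ in a countable dense set. By Vitali's theorem, for a.e. $(x,t)$ it converges for all $z$, to an entire function. Bounded convergence of $\Phi_n$ and strong $L^2_{loc}$ convergence of $u_n$ allow passage to the limit in the weak form of (2), including the initial condition. ∎

### Proof of Theorem A

Uniqueness was proved in Section 4. Take any Schwartz data $u_{0,n}$ that are bounded in $H^s_{ul}$ and tend to $u_0$ in $L^2_{loc}$. Cutting off and mollifying $u_0$ gives one such sequence, with norms $O(A)$. Apply Proposition 4 to the solutions $u_n$, with an exponent $a'\in(\frac12-s,a)$ in place of $a$.

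*Compactness in $L^2_{loc}$.* Fix $\eta\ge\eta_1$ and write $m_n=m_{i\eta}[u_n]$. By (9), $m_x=-\sigma\overline{W_\eta}-um^2$. Hence, locally in space-time,
$$\|\partial_xm_n\|_{L^2}+\|u_n+2\sigma\eta\bar m_n\|_{L^2}\lesssim_T\eta^{-s}.\tag{37}$$
Since $|m_n|\le\frac12$, (6) gives
$$\partial_tm_n=\partial_xO(|u_n|)+O(\eta^2+|u_n|^2).\tag{38}$$
So $(m_n)$ is precompact in $L^2_{loc}$ for each $\eta$. Letting $\eta\to\infty$ in (37) shows that $(u_n)$ is precompact too. Pass to a subsequence with limit $u$. By (21), $u$ satisfies (4) and the bound in part 3.

*Uniform convergence in time.* The functions $|u_n|^2$ converge in $L^1_{loc}$. By (38), the $m_n$ are therefore equicontinuous in $t$ as distributions. By (16) they are bounded in $H^{1-a'}_{ul}$. So they converge in $C([0,T];H^{1-a}_{loc})$.

Solving (9) and its conjugate for $\bar u_n$ gives
$$\bar u_n=\frac{m_n^2\bar v_n-\sigma v_n}{1-|m_n|^4},\qquad v_n=(\partial_x+2\eta)m_n.$$
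The space $H^{1-a}$ is an algebra whose elements are multipliers on $H^{-a}$. Hence $u_n\to u$ in $C([0,T];H^{-a}_{loc})$. Together with (16), this proves part 1.

*The limit is a Lax solution.* At $z_0=i\eta_1$ we have $|m^\pm|\le\frac12$. So the two Jost solutions of $u_n$ are uniformly transversal. By (8), their lengths vary by bounded factors on bounded $x$-intervals. The transfer matrices at $z_0$ are therefore locally bounded, uniformly in $n$ and $t$.

Duhamel's formula, with the bounded perturbation $-i(z-z_0)J$, extends this bound to compact sets of $z$. Lemma 5 now applies with $\Theta_n=0$.

By uniqueness, the whole sequence converges, and the limits for different $T$ and different approximations agree. This proves global existence, and part 2 for Schwartz sequences.

For a general sequence in part 2, choose Schwartz data, bounded in $H^s_{ul}$, that approximate $u_{0,n}$ within $1/n$ and whose solutions approximate $u_n$ within $1/n$, in metrics for the relevant topologies. The Schwartz case then applies.

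*Part 4.* Let $\Pi_N$ be the Littlewood–Paley projections in $x$. For $N\ge\eta_1$, (16) and (37) with $\eta=N$ give
$$\|\Pi_N(\chi u_n)\|_{L^2_{t,x}}\lesssim_TN^{-s}.$$
Bernstein's inequality and (16) give $\|\Pi_N(\chi u_n)\|_{L^\infty_{t,x}}\lesssim_TN^{1/2+a'}$. Interpolating,
$$\|\Pi_N(\chi u_n)\|_{L^3_{t,x}}\lesssim_TN^{(1/2+a'-2s)/3}.$$
If $s>\frac13$, we may choose $a'$ so that this exponent is negative. The high-frequency tails are then uniformly small in $L^3$, and each frequency piece converges in $L^3$. The same holds for translates of $\chi$. So $u_n\to u$ in $L^3_{loc}$, and (1) passes to the limit. ∎

### Proof of Theorem B

It remains to prove the second assertion. Let $u$ be a distributional solution in the stated class, and let $u_n$ be its mollifications in $x$. They are smooth in $x$ and absolutely continuous in $t$. Since $u\in L^3_{loc}$,
$$e_n:=\partial_tu_n-i\partial_x^2u_n-2i\sigma|u_n|^2u_n\to0\quad\text{in }L^1_{loc}.$$
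Define $\Phi_n$ by solving $\Phi_t=V[u_n]\Phi$ along $x=0$, starting from $I$, and then solving $\Phi_x=U[u_n]\Phi$. Its transfer matrices $\mathcal T_n(x,y)$ are locally bounded, uniformly in $n$, because $u\in L^\infty_tL^2_{ul}$.

By (3) and variation of constants,
$$\partial_t\Phi_n=(V[u_n]+\Theta_n)\Phi_n,\qquad\Theta_n(x)=\int_0^x\mathcal T_n(x,y)\,Q[e_n(y)]\,\mathcal T_n(y,x)\,dy.$$
Thus $\Theta_n\to0$ in $L^1_{loc}$, locally uniformly in $z$, and Lemma 5 applies. ∎

### Proof of Theorem C

We use the explicit solution underlying the ill-posedness argument of Kenig, Ponce and Vega [8]:
$$u(x,t)=(1-t)^{-1/2}\exp\Big(-\frac{ix^2}{4(1-t)}-2i\sigma\log(1-t)\Big).$$
It is smooth and bounded on $\mathbb R\times[0,T]$ for each $T<1$. By Theorem B it is the only Lax solution there. Since $|u|^2=(1-t)^{-1}$, condition (4) fails on $[0,1]$.

As $t\uparrow1$, the product $e^{2i\sigma\log(1-t)}u(t)$ tends to a nonzero multiple of $\delta_0$. The phase factor has no limit, so neither does $u(t)$. ∎

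### Proof of Corollary D

Closed balls of $H^s_{ul}$ are compact in $L^2_{loc}$. By Theorem A(2), the solution map is uniformly continuous on them.

Apply this to all translates of two data $u_0,v_0$ in such a ball. For each $\varepsilon>0$ there is $\delta>0$ such that
$$\|u_0-v_0\|_{L^2_{ul}}\le\delta\quad\Longrightarrow\quad\sup_{|t|\le T}\|u(t)-v(t)\|_{H^{-a}_{ul}}\le\varepsilon.$$
The solution map commutes with translations, so it sends a precompact translation orbit to a precompact translation orbit. ∎
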